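\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\be}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\tS}{\tilde{\mathcal S}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{The local semicircle law with optimal error\\ for random regular graphs of every degree}
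\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove entrywise and isotropic local semicircle laws for the uniform random $d$-regular graph on $N$ vertices, for all $3\le d\le N-4$ and on the whole upper half-plane, including the spectral edges. Apart from a necessary term $d^{-1/2}$, the entrywise error has the same order as for the Gaussian Orthogonal Ensemble, with no loss in the logarithm. In particular, every nontrivial eigenvector has overlap $O(\sqrt{\log N/N})$ with any given deterministic unit vector.
\end{abstract}

\section{Introduction and results}

\subsection{Introduction}

A local semicircle law compares the Green's function of a random matrix at $z=E+\ii\eta\in\C_+$ with $m(z)I$. Here $m$ is the Stieltjes transform of the semicircle law, the solution in $\C_+$ of $m^2+zm+1=0$. For the Gaussian Orthogonal Ensemble, the benchmark for the entrywise error is
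\begin{equation}
\Phi(z):=\sqrt{\frac{\im m(z)\,\log N}{N\eta}}+\frac{\log N}{N\eta}.
\end{equation}

For random regular graphs, the first local law near the optimal scale is due to Bauerschmidt, Knowles and Yau \cite[Theorem 1.1]{BKY}. It involves a parameter $\xi$ with $\xi\log\xi\gg(\log N)^2$. For the uniform model it requires $\xi^2\ll d\ll(N/\xi)^{2/3}$ and $\eta\gg\xi^2/N$, and its error is $\xi(N\eta)^{-1/2}+\xi\min(d,N^2/d^3)^{-1/2}$. Near the edges, the diagonal entries are controlled only by the square root of this quantity.

We show that the error is $O(\Phi+d^{-1/2})$ for all $3\le d\le N/2$ and all $z\in\C_+$. Larger degrees follow by taking complements. We also prove an isotropic law with the same $\Phi$. For small degrees we identify the term of order $d^{-1/2}$.

The proof uses one switching at a time. We write each error as an average of a function that changes sign when the switching is reversed, and obtain Gaussian tails from an inequality for exchangeable pairs. Three choices of switchings are needed. For large $d$ we switch an edge at a given vertex, with weights chosen to make the resulting identity exact at every density. For small $d$ and $N\eta\ge N^{\eps}$ we switch a boundary edge of a neighbourhood that no short walk can leave and reenter. For small $d$ on the remaining scales we switch a uniformly chosen edge, while moving $z$ along a characteristic. In this last case single switchings may have a large effect, and the isotropic law on the previous scale shows that this is rare.

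\paragraph{Notation.} We write $x\lesssim y$ or $x=O(y)$ if $|x|\le Cy$ for an absolute constant $C$, and $x\asymp y$ if $x\lesssim y\lesssim x$. We set $\rho:=\im m$, $q:=d-1$, $\be:=N^{-1/2}(1,\dots,1)^T$, $\Pi:=I-\be\be^T$ and $M_{uv}:=u^TMv$. We fix $\eps:=10^{-5}$ and an absolute constant $\delta>0$ that is sufficiently small compared with $\eps$. The number $N$ is always large.

\subsection{Random regular graphs}

Let $A$ be the adjacency matrix of a uniformly chosen simple $d$-regular graph on $\{1,\dots,N\}$, where $Nd$ is even. Define
\begin{equation}\label{H}
H:=\frac{A-\E A}{s},\qquad s^2:=\frac{d(N-1-d)}{N-1}.
\end{equation}
Taking the complement of the graph replaces $H$ by $-H$. In definitions and proofs we therefore assume that $d\le(N-1)/2$, so that $d/2\le s^2\le d$.

For bounded $d$, localized eigenvectors occur with polynomially small probability \cite{HY}, so some graphs have to be excluded. For $d\le N^\delta$ put
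\[
r:=\lfloor10^{-3}\log_qN\rfloor,\qquad R:=20r.
\]
A subgraph is \emph{small} if it is connected and has at most $R$ edges. Let $\Omega$ be the event that no small subgraph contains two cycles and that there are at most $N^{3/5}$ small cycles. For $d>N^\delta$, let $\Omega$ be the whole probability space. Lemma \ref{geom} shows that $\P(\Omega)\ge1-N^{-1/2}$.

\subsection{Main result}

In the next four statements $D>0$ is arbitrary, $C$ depends only on $D$, and $N\ge C$. Each conclusion holds on $\Omega$ outside an event of probability at most $N^{-D}$.

\begin{theorem}[Local semicircle law]\label{main}
Let $3\le d\le N-4$. Then, simultaneously for all $z\in\C_+$,
\[
\max_{i,j}\big|(H-z)^{-1}_{ij}-m(z)\delta_{ij}\big|\le C\Big(\Phi(z)+\frac1s\Big).
\]
If $\min(d,N-1-d)\ge(\log N)^{10}$, the restriction to $\Omega$ can be dropped.
\end{theorem}

\begin{theorem}[Isotropic law]\label{iso}
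Let $3\le d\le N-4$, and let $u,v\perp\be$ be deterministic real unit vectors. Then, simultaneously for all $z\in\C_+$,
\[
\big|u^T(H-z)^{-1}v-m(z)\,u^Tv\big|\le C\Big(\Phi(z)+\frac1s+N^{-\delta/3}\Big).
\]
\end{theorem}

For bounded $d$ these statements are upper bounds on the Green's function. To state the asymptotics, let $A_t(i,j)$ be the number of non-backtracking walks of length $t$ from $i$ to $j$, and set
\begin{equation}\label{P}
\omega:=-\frac m{\sqrt q},\qquad m_d:=\frac m{1-\omega^2},\qquad P:=m_d\sum_{t=0}^r\omega^tA_t.
\end{equation}
The function $m_d$ is the Stieltjes transform of the Kesten--McKay law.

\begin{theorem}[Local Kesten--McKay law]\label{KM}
Let $3\le d\le N^\delta$. Then, simultaneously for all $z\in\C_+$,
\[
\max_{i,j}\big|\big(\Pi(A/\sqrt q-z)^{-1}\big)_{ij}-P_{ij}(z)\big|\le C\big(\Phi(z)+N^{-\eps}\big).
\]
\end{theorem}

\begin{corollary}[Delocalization]\label{deloc}
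Let $3\le d\le N-4$, and let $u$ be a deterministic real unit vector. Then every unit eigenvector $\psi\perp\be$ of $A$ satisfies
\[
|u^T\psi|+\|\psi\|_\infty\le C\sqrt{\log N/N}.
\]
\end{corollary}

\begin{proof}
Replacing $u$ by $\Pi u$, we may assume that $u\perp\be$. If $H\psi=E\psi$, then $|u^T\psi|^2\le\eta\im u^T(H-z)^{-1}u$. Apply Theorem \ref{iso} with $\eta=1/N$. A union bound over the basis vectors gives the bound on $\|\psi\|_\infty$.
\end{proof}

\begin{remark}[Optimality]
Since $\sum_j|H_{ij}|=2s$, the matrix $G=(H-z)^{-1}$ satisfies $\max_{j\ne i}|G_{ij}|\ge|1+zG_{ii}|/(2s)$. So the term $1/s$ is necessary.

The logarithm in Theorem \ref{iso} is also necessary. Let $u,w_1,\dots,w_l$, with $l=\lfloor N/2\rfloor-1$, be disjointly supported vectors of the form $(e_i-e_j)/\sqrt2$, and let $v=l^{-1/2}\sum_aw_a$. Take $z=\ii\eta$ with $(\log N)^2/N\le\eta\le(\log N)^{-2}$. By Theorems \ref{main} and \ref{KM}, the Ward identity and averaging over the pairing, $\sum_a|G_{uw_a}|^2\asymp1/\eta$ with probability bounded below, and each term is $O(1)$. Relabelling vertices gives the $G_{uw_a}$ independent signs. The lower bound for Rademacher sums \cite{MS} then gives $|G_{uv}|\ge c\Phi$ with probability at least $N^{-1/4}$.

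The additive terms $N^{-\delta/3}$ and $N^{-\eps}$ in Theorems \ref{iso} and \ref{KM} are not claimed to be optimal. We do not treat the permutation and matching models of \cite{BKY}.
\end{remark}

\subsection{Related results}

For growing degrees, Bauerschmidt, Huang, Knowles and Yau \cite{BHKY} improved the edge behaviour of the law of \cite{BKY} for $N^c\le d\le N^{2/3-c}$, up to factors $N^{o(1)}$. He \cite[Theorem 4.1]{He} proved an entrywise law for $N^c\le d\le N/2$ with error $N^{o(1)}((N\eta)^{-1/4}+d^{-1/4})$. He also identified the shift of the spectrum that is built into \eqref{H}.

For fixed degree, Bauerschmidt, Huang and Yau \cite{BHY} approximated the Green's function by that of a local tree extension, in the bulk and for large $d$. Huang and Yau \cite{HY} extended this to all $d\ge3$ and to the edges. Both results reach the scale $(\log N)^C/N$ and give $\|\psi\|_\infty\le(\log N)^CN^{-1/2}$. They underlie the proofs of optimal rigidity and edge universality \cite{HMY1,HMY2}; for bulk universality see \cite{BH,HHW,OAI}. Our results concern the entries of the Green's function and do not imply rigidity of the extreme eigenvalues.

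An isotropic law with further logarithmic losses is given in \cite[Section 8]{BKY}. For Wigner matrices, delocalization at the rate $\sqrt{\log N/N}$ goes back to Vu and Wang \cite{VW}, and in isotropic form to Benigni and Lopatto \cite{BL}. Henheik and Knowles \cite{HK} recently proved an optimal local law and optimal isotropic delocalization in the bulk for Erd\H os--R\'enyi graphs of mean degree between $C(\log N)^2$ and $N^{1-c}$.

Several of our tools come from earlier work. Switchings go back to McKay \cite{McK}. Their use for local laws, the induction over $O(\log N)$ scales, and the passage to isotropic estimates by exchangeability follow \cite{BKY}. Switching the boundary of a neighbourhood is the idea of \cite{BHY,HY}, and integration by parts with single switchings is used in \cite{BHKY,He}. Lemma \ref{stein} is a variant of Chatterjee's inequality for exchangeable pairs \cite{Ch}. The method of characteristics is due to Pastur \cite{Pa}; see also \cite{SW,HK}. Formula \eqref{bass} is a form of the Ihara--Bass identity \cite{Ba}, and $\Omega$ is a tangle-free condition in the sense of \cite{Fr,Bo}. None of the cited local laws is used in the proofs.

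\section{Preliminaries and the self-improving estimate}

In this section we reduce Theorems \ref{main} and \ref{KM} to Proposition \ref{improve}, which is proved in Sections \ref{s:sw}--\ref{s:flow}. Theorem \ref{iso} is deduced in Section \ref{s:iso}. From now on, \emph{walk} means non-backtracking walk.

\begin{lemma}\label{geom}
Let $d\le N^\delta$. Then $\P(\Omega)\ge1-N^{-1/2}$. In a graph with at most one cycle, two vertices are joined by at most two walks of each length. On $\Omega$ we have $A_t(i,j)\le2$ for $t\le r$.
\end{lemma}

\begin{proof}
Let $F$ be a set of at most $R$ edges, and let $ix\notin F$. In a graph containing $F\cup\{ix\}$, there are $Nd-O(d^2+R)$ ways to replace $ix$ and another edge $yj\notin F$ by $iy$ and $xj$. Each resulting graph arises in at most $d^2$ ways. By induction, $F$ is present with probability at most $(2d/N)^{|F|}$.

We have $(2d)^R\le q^{3R}\le N^{0.06}$. A minimal small subgraph with two cycles has one more edge than vertices, and there are $O(R^3)$ isomorphism types. So the expected number of such subgraphs is $O(R^3N^{-0.94})$. The expected number of small cycles is at most $RN^{0.06}$. Markov's inequality gives the first claim.

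If there is exactly one cycle, of length $l$, the walks between two given vertices are indexed by a winding number $w\in\mathbb Z$. Their lengths have the form $c+|c'+wl|$, except that a walk with $c'+wl=0$ may be shorter. This proves the second claim. The third follows because three walks of length at most $r$ from the same vertex form a small subgraph.
\end{proof}

\subsection{The two regimes}

We treat two regimes in parallel, with the following conventions. Note that $s$ and $H$ are redefined in the sparse regime.
\[
\begin{array}{c|c|c}
&\text{dense: }(\log N)^{10}\le d\le(N-1)/2&\text{sparse: }3\le d\le N^\delta\\\hline
s,\ H&\text{as in \eqref{H}}&\sqrt q,\ A/\sqrt q\\
P,\ g_0&mI,\ m&\text{as in \eqref{P}},\ m_d\\
k&\text{either }1\text{ or }\lfloor\log N\rfloor&\lfloor\log N\rfloor\\
\varphi&k^2/s&N^{-\eps}\\
n(z)&N\eta&N\eta(\rho+\eta+\varphi)
\end{array}
\]
In both regimes we set
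\[
G:=\Pi(H-z)^{-1},\qquad g:=N^{-1}\operatorname{tr}G,\qquad X:=G-P.
\]
The rows of $G$ sum to zero, and the Ward identity reads $\|Gu\|^2=\im G_{uu}/\eta$. Since $|m|\le1$ and $m'=m^2/(1-m^2)$, we have $\re m'\ge-1/2$. Hence $n(z)/\eta$ is nondecreasing in $\eta$.

A \emph{test vector} is a deterministic real unit vector with at most $k$ nonzero entries. In the sparse regime, a vertex set is \emph{separated} if its points are at mutual distance greater than $R$. We let $\Omega_{uv}$ be the event that $\Omega$ holds, the support of $u$ is separated, and the support of $v$ is separated. In the dense regime every set counts as separated, and $\Omega_{uv}$ is the whole space.

On $\Omega_{uv}$ in the sparse regime, each point of one support is within distance $r$ of at most one point of the other. Lemma \ref{geom} therefore shows that $P_{uv}$, as a function of $m$ in the unit disc, has a bounded derivative and is real for real $m$. In both regimes we obtain
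\begin{equation}\label{Pbd}
|\im P_{uv}|\lesssim\rho,\qquad|P_{uv}(z)-P_{uv}(z')|\lesssim|m(z)-m(z')|,\qquad|P_{uv}-m\,u^Tv|\lesssim|m|\,d^{-1/2}.
\end{equation}

\begin{lemma}\label{extend}
Suppose that $\Omega_{uv}$ holds and that $|X_{uu}|,|X_{vv}|,|X_{uv}|\le\lambda$ at a point $z_1$ with imaginary part $\eta_1$. Then $|X_{uv}(z)|\lesssim(\rho(z_1)+\lambda)\eta_1/\eta$ for all $z\in\C_+$ with $|z-z_1|\le\eta_1$.
\end{lemma}

\begin{proof}
We have $\|G(z)u\|\le(1+\eta_1/\eta)\|G(z_1)u\|$. The resolvent and Ward identities give
\[
|G_{uv}(z)-G_{uv}(z_1)|\le(1+\eta_1/\eta)\big(\im G_{uu}(z_1)\im G_{vv}(z_1)\big)^{1/2}.
\]
The same estimate applies to the Stieltjes transform $m$. Now use \eqref{Pbd}.
\end{proof}

\subsection{The self-improving estimate}

We use three large constants $K,K_0,K_1$, chosen in this order. In Proposition \ref{improve} and its proof, implicit constants do not depend on them. A pair $(z,p)$ is \emph{admissible} if
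\[
\xi:=p/\log N\ge1\qquad\text{and}\qquad n(z)\ge K_1\ee^{\xi/K_0}\log N.
\]
Given $p$, a statement holds \emph{with high probability} (w.h.p.) on an event $\cX$ if the probability that $\cX$ occurs and the statement fails is at most $N^{O(1)}\ee^{-p}$. Define
\[
\Psi:=\sqrt{\frac{p\rho}{N\eta}}+\frac p{N\eta}+\varphi,\qquad\sigma^2:=\frac{\rho+K\Psi}{N\eta},\qquad\Lambda:=(K\Psi)^{1-\delta}(\rho+K\Psi)^\delta.
\]
The function $\Psi$ is nonincreasing in $\eta$, because $\rho/\eta$ is.

\begin{proposition}\label{improve}
Fix $p$ and $\eta_0$, and let $\mathbf D$ be the set of $z$ with $\eta\ge\eta_0$ such that $(z,p)$ is admissible. Suppose that, for each $z\in\mathbf D$ and all test vectors $u,v$,
\begin{equation}\label{apriori}
|X_{uv}|\lesssim\Lambda\quad\text{w.h.p.\ on }\Omega_{uv}.
\end{equation}
Then, for the same $z,u,v$, we have $|X_{uv}|\lesssim K^{3/4}\Psi$ w.h.p.\ on $\Omega_{uv}$.
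\end{proposition}

\begin{corollary}\label{tail}
For each $D\ge1$ there is $C$ such that, for all $z\in\C_+$, $t\ge1$ and test vectors $u,v$,
\[
\P\big(\Omega_{uv}\cap\{|X_{uv}|>Ct(\Phi+\varphi)\}\big)\le3(\ee t)^{-D\log N}.
\]
\end{corollary}

\begin{proof}
Let $C_1$ be a large absolute constant. We claim that
\begin{equation}\label{claim}
\P\big(\Omega_{uv}\cap\{|X_{uv}|>K\Psi\}\big)\le\ee^{-p}\quad\text{if $p\ge\log N$ and $(z,p+C_1\log N)$ is admissible.}
\end{equation}
This is trivial for $\eta\ge N$. We assume it for $\eta\ge(1+c_1)\eta_0$, where $c_1>0$ depends only on $\delta$, and prove it for $\eta\ge\eta_0$. We take $K_0\ge D$ so large that $\ee^{C_1/K_0}\le1+c_1$.

Let $(z,p)$ be admissible with $\eta\ge\eta_0$. Consider the disc of radius $\eta/2$ around $z_1:=z+\ii c_1\eta$, and let $I$ be its upward vertical radius. On $I$ we have $n\ge(1+c_1)n(z)$, so \eqref{claim} applies there. A net of polynomial size shows that, w.h.p., $X_{uv}$, $X_{uu}$ and $X_{vv}$ are bounded by $2K\Psi(z)$ on $I$. By Lemma \ref{extend}, $|X_{uv}|\lesssim\rho(z)+K\Psi(z)$ on the whole disc. If $c_1$ is small, the harmonic measure of $I$ in the slit disc, seen from $z$, is at least $1-\delta$. Since $\log|X_{uv}|$ is subharmonic, \eqref{apriori} follows.

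Now apply Proposition \ref{improve} with $p+C_1\log N$ in place of $p$. The resulting bound is $O(C_1K^{3/4}\Psi)$, and it fails with probability at most $N^{O(1)-C_1}\ee^{-p}$. Choosing first $C_1$ and then $K$ large proves \eqref{claim}.

Finally, take $p=D\log N\log(\ee t)$ and define $\eta_1$ by $n(E+\ii\eta_1)=2\ee K_1t\log N$. For $\eta\ge\eta_1$, use \eqref{claim}. For $\eta<\eta_1$, use \eqref{claim} at $E+\ii\eta_1$ together with Lemma \ref{extend}. At that point $N\eta_1(\rho+\Psi)\lesssim n+p\le Ct\log N$, which gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{KM}]
Apply Corollary \ref{tail} to basis vectors, with $t=1$ and a larger $D$, and with $k=1$ in the dense regime. A net gives the bound simultaneously for $|z|\le N$ and $\eta\ge1/N$. Lemma \ref{extend} extends it to $\eta<1/N$, and it is trivial for $|z|\ge N$. This proves Theorem \ref{KM}. It also proves Theorem \ref{main} in the dense regime, where $(H-z)^{-1}-G$ has entries $-1/(Nz)$.

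In the sparse regime, the last bound in \eqref{Pbd} replaces $P$ by $mI$. On $\be^\perp$, the matrix \eqref{H} equals $\alpha A/\sqrt q+\beta$ with $\alpha\asymp1$ and $|\alpha-1|+|\beta|\lesssim1/d$. Its resolvent there is $\alpha^{-1}G(z')$, where $z'=(z-\beta)/\alpha$. The function $m$ is $\frac12$-H\"older continuous, and $|m'|\lesssim|z|^{-2}$ for large $z$. Hence $|m(z')-m(z)|\lesssim d^{-1/2}$ and $\Phi(z')\lesssim\Phi(z)+d^{-1/2}$. Theorem \ref{main} follows.
\end{proof}

\subsection{Conventions for the proof of Proposition \ref{improve}}

Until the end of Section \ref{s:flow} we assume \eqref{apriori} and take $z\in\mathbf D$. We may suppose that $|z|\le N$, so that $p\le4K_0(\log N)^2$.

In the sparse regime we may further suppose that $|z|\le2d^2$. Otherwise $d|\omega|\le1/d$, and the expansion $(H-z)^{-1}=m_d\sum_{t\ge0}\omega^tA_t$, which is contained in \eqref{bass} below, gives $|X_{uv}|\lesssim k(d^{-r}+N^{-1})\le\varphi$.

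For large $K_1$, admissibility implies $p/n\le(K\xi)^{-100}$. Since $\Psi\lesssim\sqrt{p/n}+\varphi$, the parameter $\Lambda$ is as small as we wish, and
\begin{equation}\label{par}
\sqrt p\,\sigma\lesssim\sqrt K\,\Psi,\qquad K\Psi\le\Lambda\le\rho+K\Psi,\qquad\Lambda\lesssim K\varphi^{-\delta}\Psi,\qquad\Lambda^2\le\Psi,\qquad\xi\Lambda^3\le\Psi^2.
\end{equation}
In the sparse regime with $N\eta\le N^\eps$, we have $N\eta\rho\le n\le N\eta\rho+2$. In that case
\begin{equation}\label{micro}
\rho\ge N^{-\eps},\qquad\Psi\asymp\sqrt p\,\sigma\asymp\rho\sqrt{p/n},\qquad\sqrt\xi\,\Lambda\lesssim\Psi(\rho/\Psi)^{1/12},\qquad\Lambda^2\lesssim\rho\Psi.
\end{equation}

\section{Switchings and concentration}\label{s:sw}

\subsection{Switchings}

A \emph{switching} is a tuple $(i,x,y,j)$ of distinct vertices such that $ix$ and $yj$ are edges and $iy$ and $xj$ are not. It replaces the first two edges by the last two. Its \emph{reverse} is the switching $(i,y,x,j)$ of the new graph. A tilde denotes quantities of the new graph. With $a:=e_i-e_j$ and $b:=e_x-e_y$, we have $\tilde A=A-ab^T-ba^T$, and so
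\begin{equation}\label{res}
\tilde G-G=s^{-1}G(ab^T+ba^T)\tilde G=s^{-1}\tilde G(ab^T+ba^T)G.
\end{equation}
Reversal fixes $a$ and changes the sign of $b$.

Fix test vectors $u,v$. By a union bound, w.h.p.\ on $\Omega_{uv}$ we have $|X_{u'v'}|\lesssim\Lambda$ whenever each of $u',v'$ is a basis vector or is obtained from $u$ or $v$ by changing signs of entries. A graph has at most $N^4$ switchings, so w.h.p.\ the same bounds hold in every graph of $\Omega_{uv}$ that is one switching away. We always work on this event. By \eqref{Pbd}, the Ward identity and \eqref{res}, we then have
\begin{equation}\label{ward}
|G_{u'v'}|\lesssim1,\qquad\frac1N\sum_x|G_{u'x}|^2\lesssim\sigma^2,\qquad|\tilde g-g|\lesssim\frac{\sigma^2}s.
\end{equation}

The bound \eqref{apriori} for general test vectors also controls a higher moment of the rows.

\begin{lemma}\label{six}
W.h.p.\ on $\Omega_{uu}$ we have $N^{-1}\sum_x|X_{ux}|^6\lesssim(\Lambda/\sqrt k)^6$.
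\end{lemma}

\begin{proof}
Let $C_0$ be the constant in \eqref{apriori}, and let $1\le l\le k$. Call an $l$-set $S$ bad if it is separated and $|\sum_{x\in S}X_{ux}|>C_0\Lambda\sqrt l$. By \eqref{apriori} and Markov's inequality, w.h.p.\ at most a fraction $1/N$ of all $l$-sets is bad.

Suppose that the set $\{x:\re X_{ux}>C_0\Lambda/\sqrt l\}$ had density at least $N^{-1/(2l)}$. In the sparse regime, balls of radius $R$ have at most $N^{0.03}$ vertices. In both regimes, a uniform $l$-set would therefore be a separated subset of this set with probability at least $\frac12N^{-1/2}$, which is a contradiction. The same argument applies to $-\re X_{ux}$ and $\pm\im X_{ux}$.

Thus $|X_{ux}|>2C_0\Lambda/\sqrt l$ for at most a fraction $4N^{-1/(2l)}$ of the vertices, while $|X_{ux}|\le C_0\Lambda$ for all $x$. The claim follows from $\sum_{l\ge1}l^{-4}N^{-1/(4l)}\lesssim(\log N)^{-3}$.
\end{proof}

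\subsection{Concentration}

A \emph{system of moves} on a set $\cX$ of graphs is a set of pairs, each consisting of a graph in $\cX$ and one of its switchings. It must be closed under reversal, and it carries nonnegative weights that are invariant under reversal. For a function $F$ of a move, let $\tilde F$ be its value at the reversed move. Let $\av F$ be its weighted sum over the moves from a given graph. Since the graph is uniformly distributed,
\begin{equation}\label{rev}
\E\,\mathbf 1_\cX\av F=\E\,\mathbf 1_\cX\av{\tilde F}.
\end{equation}

\begin{definition}
Let $f$ be a function on $\cX$, let $\theta$ be a function of a move with $\tilde\theta=-\theta$, and let $\lambda,\tau>0$. The pair $(f,\theta)$ is \emph{$(\lambda,\tau)$-controlled} if there is a function $V\ge0$ of a move with the following property. W.h.p.\ on $\cX$, we have $\av V\le\tau\lambda^2/p$, and every move with $\theta\ne0$ satisfies
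\begin{equation}\label{ctrl}
|\tilde f-f|\le\lambda/p,\qquad|\theta|\,|\tilde f-f|\le V+\tilde V.
\end{equation}
\end{definition}

Because of the term $\tilde V$, the function $V$ only has to account for the edges that a move creates, and not for those it removes. In the next lemma all functions, weights and parameters, as well as $1/\lambda$ and $\partial_tf_t$, are assumed to be bounded by $N^{O(1)}$. In our applications this follows from $\|G\|\le1/\eta\lesssim N$.

\begin{lemma}\label{stein}
The following hold, with all high probability statements taken on $\cX$.
\begin{enumerate}
\item[(i)] If $(f,\theta)$ is $(\lambda,1)$-controlled and $|f-\av\theta|\le\lambda$ w.h.p., then $|f|\lesssim\lambda$ w.h.p.
\item[(ii)] Let $f_t$ be continuously differentiable in $t\in[0,T]$, and let $\int_0^T\tau_t\,dt\le1$. Suppose that for each $t$ the pair $(f_t,\theta_t)$ is $(\lambda,\tau_t)$-controlled and $|\partial_tf_t+\av{\theta_t}|\le\lambda\tau_t$ w.h.p. If $|f_T|\le\lambda$ w.h.p., then $|f_0|\lesssim\lambda$ w.h.p.
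\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to bound the upper tail for real $f$ and $\theta$. Expectations are restricted to $\cX$, and $\mathcal E$ denotes any quantity bounded by $N^{O(1)}\ee^{-p}$. Let $\chi(x):=\ee^x/(1+\ee^x)$, and let $\nu$ be $\chi$ or $\chi'$ evaluated at $pf/\lambda$ plus a constant. Then $0<\nu\le1$. Both $\log\chi$ and $\log\chi'$ are $1$-Lipschitz, so \eqref{ctrl} gives
\[
|\nu-\tilde\nu|\le\frac{3p}\lambda|\tilde f-f|\min(\nu,\tilde\nu).
\]
Using \eqref{rev} twice, we find that
\begin{equation}\label{key}
\E\,\nu\av\theta=\frac12\E\av{(\nu-\tilde\nu)\theta}\le\frac{3p}{2\lambda}\E\av{\nu V+\tilde\nu\tilde V}+\mathcal E\le3\tau\lambda\,\E\nu+\mathcal E.
\end{equation}

For (i), take $\nu=\chi(p(f/\lambda-5))$. Then \eqref{key} gives $\E\,\nu(f-4\lambda)\le\mathcal E$. We have $\nu\le\ee^{-p}$ where $f\le4\lambda$, and $\nu\ge1/2$ where $f\ge5\lambda$. Hence $f<5\lambda$ w.h.p.

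For (ii), put $F_t:=p\big(f_t/\lambda-2-4\int_t^T\tau_{t'}\,dt'\big)$ and $\nu=\chi'(F_t)$. By \eqref{key},
\[
-\partial_t\E\chi(F_t)=\frac p\lambda\,\E\,\nu\,(-\partial_tf_t-4\lambda\tau_t)\le\mathcal E.
\]
Since $\E\chi(F_T)\le\mathcal E$, we get $\E\chi(F_0)\le\mathcal E$. Hence $f_0<6\lambda$ w.h.p.
\end{proof}

\section{Dense graphs}

For $x\ne y$, let $d_{xy}$ be the number of vertices other than $x$ that are adjacent to $y$ but not to $x$. By regularity, $d_{xy}=d_{yx}$. The switching $(i,x,y,j)$ does not change $d_{xy}$, so the weight
\begin{equation}\label{weight}
w(i,x,y,j):=\frac1{d(N-1-d)\,d_{xy}}
\end{equation}
is invariant under reversal. For fixed $i$, these weights form a probability measure, whose expectation we denote by $\E^i$. Under it, $x$ is a uniform neighbour of $i$, and $y\ne i$ is an independent uniform non-neighbour. Since $H_{ix}=s/d$ and $H_{iy}=-s/(N-1-d)$, we have the exact identity
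\begin{equation}\label{exact}
\Pi_{iv}+zG_{iv}=(HG)_{iv}=s\,\E^iG_{bv}.
\end{equation}

\begin{lemma}\label{codeg}
In the dense regime, w.h.p.\ $d_{xy}=s^2+O(\sqrt{pd})$ for all $x\ne y$.
\end{lemma}

\begin{proof}
Fix $i\ne l$ and $\iota\in\{0,1\}$, and let $\pi_t$ be the probability of the event $B_t:=\{d_{il}=t,\ A_{il}=\iota\}$. Consider the switchings $(i,x,y,j)$ in which $x$ is adjacent to $l$ and $y\ne l$ is not, and give them weight $1/d_{xy}$. They lead from $B_t$ to $B_{t+1}$. From a graph in $B_t$, their total weight is
\[
\alpha_t:=(d-\iota-t)(N-2-d+\iota-t).
\]
Their reverses are obtained by choosing one of $(t+1)^2$ pairs $(y,x)$ and then any allowed $j\ne l$. Therefore
\begin{equation}\label{ratio}
\alpha_t\pi_t=\E\,\mathbf 1_{B_{t+1}}\sum_{(y,x)}(1-1/d_{xy}).
\end{equation}
For $0\le t<d$ we have $\alpha(t+1)\le\alpha_t\le\alpha(t)$, where
\[
\alpha(t):=(d-t)(N-1-d-t)=t^2+(N-1)(s^2-t).
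\]
Thus $\pi_{t+1}\ge(1+(s^2-t-1)/d)\pi_t$ for $t\le s^2-1$. This gives $\pi_t\lesssim\ee^{-c(s^2-t)^2/d}$ for $t\le s^2$.

In particular, all $d_{xy}$ are at least $d/4$ outside an event of probability $O(N^3\ee^{-cd})$. Inserting this into \eqref{ratio} gives
\[
\pi_{t+1}\le\big(1-(t-s^2-5)/d\big)\pi_t+O(N^3\ee^{-cd})\qquad(t\ge s^2).
\]
Since $p=o(d)$, iteration gives the upper tail.
\end{proof}

On this event, the laws of $y$ and of $j$ under $\E^i$ are bounded by $C/N$ at every vertex.

\begin{proposition}\label{dense}
In the dense regime, $X_{uv}=m^2(g-m)\,u^Tv+O(\sqrt K\Psi)$ w.h.p.
\end{proposition}

\begin{proof}
Since $\Lambda^2\le\Psi$, it suffices to bound $f:=X_{uv}-m(g-m)G_{uv}$. The moves are the switchings with $i$ in the support of $u$ and with $x,y,j$ outside the supports of $u$ and $v$. They carry the weights \eqref{weight}. For fixed $i$, the excluded switchings have total weight $O(k/d)$.

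Put $\hat G:=(G+\tilde G)/2$, which is invariant under reversal. By \eqref{res}, the relevant entries of $\tilde G-G$ are $O(1/s)$, and
\begin{align*}
sG_{bv}&=s\hat G_{bv}-\tfrac12\big(\hat G_{ab}\hat G_{bv}+G_{bb}G_{av}\big)+O(1/s)\\
&=s\hat G_{bv}-\tfrac12\hat G_{ab}(\hat G_{xv}+\hat G_{yv})-\tfrac12(G_{xx}+G_{yy})G_{iv}+O\big(|G_{yv}|+|G_{jv}|+|G_{xy}|+1/s\big).
\end{align*}
By \eqref{ward}, the last error has $\E^i$-average $O(\sigma+1/s)$. With $\beta:=\frac12-\frac d{N-1}$, we also have
\[
\tfrac12\E^i(G_{xx}+G_{yy})=g+\beta\,\E^i(G_{xx}-G_{yy})+O(1/N).
\]
Multiply \eqref{exact} by $-mu_i$ and sum over $i$. Since $m(z+m)=-1$ and $\sum_i|u_i|\le\sqrt k\le\sqrt p$, we obtain $f=\av\theta+O(\sqrt p\,\sigma+\varphi)$, where
\[
\theta:=-mu_i\Big[s\hat G_{bv}-\tfrac12\hat G_{ab}(\hat G_{xv}+\hat G_{yv})-\beta(\hat G_{xx}-\hat G_{yy})\hat G_{iv}\Big].
\]
Each of the three terms changes sign under reversal.

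It remains to show that $(f,\theta)$ is controlled. Both $(e_x+e_y)^TGa$ and $(e_x+e_y)^TGb=G_{xx}-G_{yy}$ are $O(\Lambda)$. Hence \eqref{res} gives
\[
\hat G_{bv}=\tilde G_{xv}-G_{yv}-\tfrac12(e_x+e_y)^T(\tilde G-G)v=\tilde G_{xv}-G_{yv}+O(\Lambda/s),
\]
and likewise with $u$ in place of $v$. Averaging the two forms of \eqref{res} gives
\[
\tilde G_{uv}-G_{uv}=s^{-1}\big(\hat G_{ua}\hat G_{bv}+\hat G_{ub}\hat G_{av}\big)+O(s^{-3}).
\]
Set
\[
Y:=|G_{yu}|+|G_{yv}|+|G_{ju}|+|G_{jv}|+\sigma+\Lambda/s,\qquad\gamma_i:=|G_{iu}|+|G_{iv}|+k^{-1/2}.
\]
Then $Y,\tilde Y\lesssim\Lambda$ and $\tilde\gamma_i\asymp\gamma_i$. The preceding formulas and \eqref{ward} yield
\[
|\theta|\lesssim s|u_i|(Y+\tilde Y),\qquad|\tilde f-f|\lesssim s^{-1}(\gamma_i+Y+\tilde Y)(Y+\tilde Y)\lesssim\Lambda/s\le\Psi/p.
\]
So we may take $V=C|u_i|(\gamma_i+Y)Y^2$.

The bound \eqref{apriori} for the sign changes of $u$ shows that $\sum_i|u_i|\gamma_i\lesssim1$. By \eqref{ward}, the terms $\gamma_iY^2$ therefore contribute $O(\sigma^2+\Lambda^2/s^2)$ to $\av V$. If $k=1$, the same bound holds for the terms $Y^3$. If $k=\lfloor\log N\rfloor$, Lemma \ref{six} bounds their contribution by $O(\Lambda^3/k+\sqrt k\,\sigma^3)$. In both cases \eqref{par} gives $p\av V\lesssim K\Psi^2$. Apply Lemma \ref{stein}(i) with $\lambda=C\sqrt K\Psi$.
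\end{proof}

\section{Sparse graphs}\label{s:sparse}

In this section we work in the sparse regime. We write $x\prec y$ or $x=O_\prec(y)$ if $|x|\le N^{O(\delta)}y$. Thus $d,p,|m|^{-1}\prec1$ and $\Lambda\prec\Psi$.

\subsection{Generic switchings}

Suppose that at most $N^{1/2}$ vertices are marked, including the supports of $u$ and $v$. An edge is \emph{remote} if its distance from all marked vertices and all small cycles exceeds $R$. A switching is \emph{generic} if $yj$ is remote and at distance greater than $R$ from $ix$. It is \emph{doubly generic} if $ix$ is remote as well. On $\Omega$, each of these conditions excludes a fraction $O(N^{-1/3})$ of the edges.

\begin{lemma}\label{generic}
A generic switching maps $\Omega_{uv}$ into itself. It creates no new walk of length at most $R$ between marked vertices.
\end{lemma}

\begin{proof}
Let $F$ be a small subgraph of the new graph that contains $iy$; the case of $xj$ is the same. Delete the new edges from $F$ and consider the component of $y$. By genericity it contains no cycle, no marked vertex, and none of $i,x,j$. So $F$ has an unmarked leaf. Cycles, minimal connected subgraphs with two cycles, and walks between marked vertices have no such leaf.
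\end{proof}

Our systems of moves will consist of generic or doubly generic switchings together with their reverses. Condition \eqref{ctrl} is symmetric under reversal, so it need only be checked for the former. In an average $\av\cdot$, the moves that occur only as reverses make up a fraction $O(N^{-1/3})$ of the total weight.

\subsection{Walks between half-edges}

We use matrices indexed by the vertices and the $Nd$ half-edges. Let $\bar\alpha$ be the half-edge opposite to $\alpha$. Let $J_{\alpha\beta}:=\mathbf 1(\beta=\bar\alpha)$, with $J_{\alpha\beta}:=0$ if either index is a vertex. For a vertex $x$, let $L_{\alpha x}:=1$ if $\alpha$ is $x$ or a half-edge at $x$, and $L_{\alpha x}:=0$ otherwise. The matrix $B:=LL^T-J^2$ does not depend on how the half-edges are paired. Define the symmetric matrices
\[
\cS^\circ:=(1-\omega BJ)^{-1}B,\qquad\cP:=\sum_{t=0}^r\omega^t(BJ)^tB.
\]
The entry $((BJ)^tB)_{\alpha\beta}$ counts the walks of length $t$ from the vertex of $\alpha$ to that of $\beta$ that do not start along $\alpha$ or end along $\beta$. For a half-edge $\alpha$, the empty walk is not counted when $\beta=\alpha$.

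Let $U:=(1+\omega J)^{-1}$. Then
\[
1-\omega BJ=U^{-1}-\omega LL^TJ,\qquad1-\omega L^TJUL=\frac{1-\omega A+q\omega^2}{1-\omega^2}=m_d(H-z).
\]
Hence $1-\omega BJ$ is invertible, and multiplying by it verifies that
\begin{equation}\label{bass}
\cS^\circ_{\alpha\beta}=m_d^{-1}\,e_\alpha^T(H-z)^{-1}e_\beta-(UJ^2)_{\alpha\beta}.
\end{equation}
Here $e_\alpha:=(e_x-\omega e_{x'})/(1-\omega^2)$ if $\alpha$ is the half-edge at $x$ that points to $x'$.

Let $\cS$ be the right-hand side of \eqref{bass} with $G$ in place of $(H-z)^{-1}$. Then
\begin{equation}\label{SP}
\cS_{\alpha\beta}-\cP_{\alpha\beta}=m_d^{-1}\,e_\alpha^TXe_\beta+O(q^{-r/2}).
\end{equation}
Indeed, if $P$ is inserted in \eqref{bass}, the result agrees with $\cP$ up to order $\omega^r$. After multiplication by $(1-\omega^2)^2$, the difference is a polynomial in $\omega$ with bounded coefficients. Note that $kq^{-r/2}\le\varphi$.

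Let $\E^\alpha$ denote the average over all half-edges. For a half-edge $\beta$ we have
\begin{equation}\label{means}
\begin{aligned}
\E^\alpha\cS_{\alpha v}&=0,&\qquad m_d\,\E^\alpha\cS_{\alpha\alpha}&=\frac{d-2}{d(1-\omega^2)}(g-m_d)+O(1/N),\\
\E^\alpha\cS_{\alpha\beta}&=O(1/N),&m_d\,\E^\alpha\cS_{\alpha\bar\alpha}&=\frac{1-m^2}{d\omega(1-\omega^2)}(g-m_d)+O(1/N).
\end{aligned}
\end{equation}
The identities on the left follow from $G\be=0$. Those on the right follow from $HG=\Pi+zG$ and
\[
\sum_\alpha e_\alpha e_\alpha^T=\frac{d(1+\omega^2)-2\omega A}{(1-\omega^2)^2},\qquad\sum_\alpha e_\alpha e_{\bar\alpha}^T=\frac{(1+\omega^2)A-2d\omega}{(1-\omega^2)^2}.
\]

Given a switching, label its half-edges at $i,x,y,j$ by $1,2,3,4$. The old edges are $12$ and $34$, and the new edges are $13$ and $24$. Reversal exchanges the labels $2$ and $3$. The resolvent identity $\tS^\circ-\cS^\circ=\omega\cS^\circ(\tilde J-J)\tS^\circ$ gives
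\begin{equation}\label{Sres}
\tS_{\alpha\beta}-\cS_{\alpha\beta}=\omega(\cS_{\alpha1}-\cS_{\alpha4})(\tS_{3\beta}-\tS_{2\beta})+\omega(\cS_{\alpha3}-\cS_{\alpha2})(\tS_{1\beta}-\tS_{4\beta}).
\end{equation}
We could drop the superscript $\circ$ because an entry of $\cS^\circ-\cS$ depends only on which of its indices are half-edges.

\subsection{Switching the boundary of a closed neighbourhood}

\begin{proposition}\label{meso}
If $N\eta\ge N^\eps$, then w.h.p.\ on $\Omega_{uv}$,
\[
X_{uv}=c_{uv}(g-m_d)+O(\sqrt K\Psi),\qquad|c_{uv}|\lesssim1.
\]
For vertices at distance greater than $R$ from all small cycles, $c_{ii}$ does not depend on $i$, $c_{ix}$ is the same for all edges $ix$, and $c_{ij}=0$ if the distance from $i$ to $j$ exceeds $R$.
\end{proposition}

\begin{proof}
\emph{Step 1: the neighbourhood.} Start from the supports of $u$ and $v$, with no edges. As long as some walk of length at most $3r$ has both endpoints in the current subgraph but is not contained in it, add that walk. The resulting \emph{core} does not depend on the order of the additions.

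We claim that each component is made of at most two walks. Inductively, a newly formed component is made of at most five walks, so it is small. It therefore contains at most one point of each support and at most one cycle. Each walk increases the number of edges minus the number of vertices by at least one. This difference starts from at least $-2$ and ends at most at $0$, which proves the claim.

Choose $\ell$ such that $\mu:=q^\ell\in[N^{\eps/10},N^{\eps/10+\delta}]$. Then $\Lambda\prec\mu^{-5}$. Let $\cT$ be the subgraph induced on the vertices within distance $\ell$ of the core. By construction, $\cT$ is the core with disjoint trees attached. Moreover,
\begin{equation}\label{closed}
\text{every walk of length at most $r+2$ between vertices of $\cT$ stays in $\cT$,}
\end{equation}
because an excursion could be extended by $\ell$ steps at each end to reach the core.

Let $\partial$ be the set of half-edges at vertices of $\cT$ whose edge is not in $\cT$, so that $|\partial|\prec\mu$. Define $\cS^\cT$ like $\cS^\circ$, but using only the edges of $\cT$. Its power series converges by Lemma \ref{geom}. For $\alpha\in\partial$, set $t_u(\alpha):=\omega\cS^\cT_{u\alpha}$.

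At most one point $o$ of the support of $u$ is connected to $\alpha$ in $\cT$. If it is at distance $l\ge\ell$, then $|t_u(\alpha)|^2\lesssim u_o^2q^{-l-1}$. The non-backtracking random walk from $o$ first leaves $\cT$ through $\alpha$ with probability at least $d^{-1}q^{-l}$. Consequently
\begin{equation}\label{tbd}
|t_u(\alpha)|\lesssim\mu^{-1/2},\qquad\sum_{\alpha\in\partial}|t_u(\alpha)|^2\lesssim1.
\end{equation}
Evaluate the resolvent identity for $\cS^\circ-\cS^\cT$ on the vectors $u$ and $\Pi v$. By \eqref{closed} we have $\cS^\cT_{u,\Pi v}=\cP_{uv}+O(\varphi)$, and therefore
\begin{equation}\label{bdry}
X_{uv}=m_d\sum_{\alpha\in\partial}t_u(\alpha)\cS_{\bar\alpha v}+O(\varphi).
\end{equation}
Define
\[
c_{uv}:=\frac{d-2}{d(1-\omega^2)}\sum_{\alpha\in\partial}t_u(\alpha)t_v(\alpha),\qquad f:=X_{uv}-c_{uv}(g-m_d).
\]
The stated properties of $c_{uv}$ follow from \eqref{tbd} and the construction of $\cT$.

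\emph{Step 2: the moves.} Mark the vertices of $\cT$. The moves are the generic switchings with $1\in\partial$, and their reverses, each with weight $1/(Nd)$. By Lemma \ref{generic} they preserve $\Omega_{uv}$, the core and $\cT$. Hence they preserve $P_{uv}$, $c_{uv}$, and the numbers $t_u:=t_u(1)$ and $t_v:=t_v(1)$.

For a generic move we have $\cP_{\alpha\beta}=0$ if $\alpha\in\{2,3,4\}$ and $\beta\in\{1,2,3,4,u,v\}$. This follows from \eqref{closed} and genericity. The same entries of $\tilde\cP$ vanish, as one sees by stopping a walk before its first new edge. By \eqref{SP}, these entries of $\cS$ and $\tS$ are $O_\prec(\Lambda)$. Also, $\omega\cS_{u1}$ and $\omega\tS_{u1}$ equal $t_u+O_\prec(\Lambda)$, and similarly for $v$. So \eqref{Sres} and \eqref{ward} give
\begin{align}
\tS_{\alpha v}&=\cS_{\alpha v}+(\cS_{\alpha3}-\cS_{\alpha2})t_v+O_\prec(\Lambda^2)\qquad(\alpha=2,3),\label{exp1}\\
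\tilde f-f&=m_dt_u(\tS_{3v}-\tS_{2v})+m_dt_v(\cS_{3u}-\cS_{2u})+O_\prec(\Lambda^2).\label{exp2}
\end{align}
Formula \eqref{exp1} also holds with $u$ in place of $v$.

\emph{Step 3: concentration.} Let $\theta:=m_dt_u(\cS_{2v}-\tS_{3v})$, so that $\tilde\theta=-\theta$. Insert \eqref{exp1}, average over the half-edge $3$ using \eqref{means}, and sum over $1\in\partial$ using \eqref{bdry}. The result is
\[
\av\theta=f+O(\varphi)+O_\prec\big(\mu^{1/2}(\Lambda^2+N^{-1/3})\big)=f+O(\Psi).
\]
Put $t:=|t_u|+|t_v|+\mu^{-1}$ and $Y:=|m_d|(|\cS_{3u}|+|\cS_{3v}|)+\mu^{-1/3}\Lambda$. By \eqref{exp1} and \eqref{exp2},
\[
|\theta|+|\tilde f-f|\lesssim t(Y+\tilde Y)\prec\mu^{-1/2}\Psi.
\]
So \eqref{ctrl} holds with $\lambda=C\sqrt K\Psi$ and $V=Ct^2Y^2$. By \eqref{ward} and \eqref{tbd},
\[
\av V\lesssim\sigma^2+\mu^{-2/3}\Lambda^2\lesssim K\Psi^2/p.
\]
Lemma \ref{stein}(i) completes the proof.
\end{proof}

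\section{The self-consistent equation}

Propositions \ref{dense} and \ref{meso} leave only the trace to be estimated. We do this in both regimes at once, using the ratio of the characteristic polynomials before and after a switching.

\begin{proposition}\label{trace}
For each $z\in\mathbf D$ we have $|g-g_0|\lesssim\Theta:=K^{3/4}\Psi$ w.h.p.\ (on $\Omega$ in the sparse regime).
\end{proposition}

\begin{proof}
\emph{Step 1: the equation.} Put $\kappa:=|z^2-4|^{1/2}$, so that $\kappa\ge\im(z+2m)\ge\rho$. Define
\begin{align*}
h&:=(1+zg)/s,&Q(g)&:=g^2+sh&&\text{(dense)},\\
h&:=s(1+zg)/d,&Q(g)&:=g^2+sh-h^2&&\text{(sparse)}.
\end{align*}
The quadratic polynomial $Q$ vanishes at $g_0$. Its discriminant is $z^2-4$ in the dense regime and $(q/d)^2(z^2-4)$ in the sparse regime.

By \eqref{apriori} we have $g=g_0+O(\Lambda)$. In the sparse regime, $h$ is the average of $G$ over the edges, up to $O(1/N)$, so $h=\omega m_d+O(\Lambda)$. In both regimes it follows that
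\begin{equation}\label{Q'}
|Q'(g_0)|\asymp\kappa,\qquad Q'(g)=Q'(g_0)+O((1+|z|)\Lambda).
\end{equation}
In particular $|Q'(g)|\lesssim\kappa+\Lambda$ and $|Q(g)|\lesssim(\kappa+\Lambda)\Lambda$.

The moves are all switchings in the dense regime. In the sparse regime they are the doubly generic switchings, with no marked vertices, and their reverses. The weights are \eqref{weight} divided by $N$. Let $\Lambda_1^2:=\min(\Lambda^2,K\Psi^2+\rho\Psi)$. W.h.p., all switchings in the dense regime, and all doubly generic ones in the sparse regime, satisfy
\begin{equation}\label{abc}
G_{aa}=2g+O(\Lambda_1),\qquad G_{bb}=2g+O(\Lambda_1),\qquad G_{ab}=2h+O(\Lambda_1).
\end{equation}
Moreover,
\begin{equation}\label{abcmean}
|\av{G_{aa}-2g}|+|\av{G_{bb}-2g}|+s|\av{G_{ab}-2h}|\lesssim\Lambda_1^2.
\end{equation}

We first check these in the sparse regime. Away from the small cycles, $G_{ii}$ is constant up to $O(\Lambda_1)$, the same holds for $G_{ix}$ on edges, and the entries between distant vertices are $O(\Lambda_1)$. For $N\eta\ge N^\eps$ this is Proposition \ref{meso}, and otherwise it follows from \eqref{apriori} and \eqref{micro}. Averaging identifies the two constants with $g$ and $h$, which gives \eqref{abc}. The two edges of a move are independent and uniform up to $O(N^{-1/3})$ in total variation. Since $G\be=0$, this gives \eqref{abcmean}.

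In the dense regime, the weights are invariant under $(i,x,y,j)\mapsto(j,y,x,i)$, and each of the four vertices is uniformly distributed. So \eqref{exact} gives $s\av{G_{ab}}=2sh-2/N$. Proposition \ref{dense} then yields \eqref{abc}, and also $h=O(\Lambda_1)$. Relative to the uniform law on pairs of distinct vertices, $(x,y)$ has density $d_{xy}/s^2$. The density of $(i,j)$ is a sum of $d_{ij}^2$ terms $1/(s^2d_{xy})$. By Lemma \ref{codeg}, both densities are $1+O(\sqrt{p/d})$. Hence $\av{G_{xy}}$ and $\av{G_{ij}}$ are $O(1/N+\sigma\sqrt{p/d})=O(\Lambda_1^2)$, which gives \eqref{abcmean}.

\emph{Step 2: concentration.} We have
\[
\frac{\det(\tilde H-z)}{\det(H-z)}=1-\frac{4Z}{s^2},\qquad Z:=\frac s2G_{ab}+\frac14\big(G_{aa}G_{bb}-G_{ab}^2\big).
\]
The reversed move gives the reciprocal ratio, so $\tilde Z=-Z/(1-4Z/s^2)$. For the switchings in \eqref{abc}, we have $|Z|\lesssim s\Lambda$ by \eqref{apriori}, and $Z=Q(g)+O(s\Lambda_1)$. Thus
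\[
\theta:=\tfrac12(Z-\tilde Z)=Z+O(|Z|^2/s^2)=Z+O\big(\Lambda_1^2+(\kappa+\Lambda)\Lambda^2\big).
\]
Expanding $Z$ around $(2g,2g,2h)$ and using \eqref{abcmean}, we get
\[
\av\theta=Q(g)+O\big(\Lambda_1^2+(\kappa+\Lambda)\Lambda^2\big).
\]
By \eqref{ward}, $|Q(\tilde g)-Q(g)|\lesssim(\kappa+\Lambda)\sigma^2/s$. Also $|\theta|\lesssim s\Lambda$. So Lemma \ref{stein}(i) applies to $f=Q(g)$, with the constant function $V=C\Lambda(\kappa+\Lambda)\sigma^2$. Together with \eqref{par}, it gives
\begin{equation}\label{sce}
|Q(g)|\lesssim\Lambda_1^2+(\kappa+\Lambda)(\Lambda^2+\sqrt p\,\sigma)\lesssim\Theta(\kappa+\Theta)\qquad\text{w.h.p.}
\end{equation}

\emph{Step 3: stability.} If $\kappa\ge1/10$, then \eqref{Q'} gives $|Q(g)|\asymp\kappa|g-g_0|$, and we are done. Otherwise, consider the vertical segment from $z$ up to the point where $\kappa=1/10$. It lies in $\mathbf D$, and by a net argument \eqref{sce} holds w.h.p.\ on all of it.

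On this segment the leading coefficient of $Q$, which is $1$ or $1-qz^2/d^2$, has modulus between $1/10$ and $2$. So the two roots of $Q$ are at distance of order $\kappa$, and \eqref{sce} places $g$ within $O(\Theta)$ of one of them. This suffices if $\kappa\lesssim\Theta$ at $z$. If not, the two alternatives are disjoint along the whole segment, because $\kappa$ increases and $\Theta$ decreases with $\eta$. At the top of the segment the root is $g_0$. By continuity it is $g_0$ at $z$.
\end{proof}

Propositions \ref{dense}, \ref{meso} and \ref{trace} prove Proposition \ref{improve}, except in the sparse regime with $N\eta<N^\eps$.

\section{Sparse graphs on the smallest scales}\label{s:flow}

\begin{proof}[End of the proof of Proposition \ref{improve}]
\emph{Step 1: the characteristic.} Let $z\in\mathbf D$ with $N\eta<N^\eps$, in the sparse regime. Since $\eta=\rho(|m|^{-2}-1)$, the first bound in \eqref{micro} gives $|m|\asymp1$. Define $z_t$ by $m(z_t)=\ee^{-t}m(z)$. Then
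\[
\rho_t=\ee^{-t}\rho,\qquad\rho_t+\eta_t=\ee^t(\rho+\eta).
\]
Both $\eta_t$ and $n(z_t)$ increase with $t$, so $z_t\in\mathbf D$. Define $T$ by $N\eta_T=N^\eps$. Then $T\lesssim N^{2\eps-1}$. On $[0,T]$ the relations \eqref{micro} hold, $\partial_t\eta_t\asymp\rho$, and $\Psi_t\asymp\Psi_0\sqrt{\eta/\eta_t}$. Therefore
\begin{equation}\label{int}
\int_0^TN\sigma_t^2\Psi_t\,dt\asymp\int_0^T\Psi_t\,\frac{\partial_t\eta_t}{\eta_t}\,dt\lesssim\Psi_0.
\end{equation}
We apply Lemma \ref{stein}(ii) with
\[
f_t:=(\cS-\cP)_{uv}(z_t)=\frac{X_{uv}(z_t)}{m_d(z_t)},\qquad\lambda:=CK^{3/4}\Psi_0,\qquad\tau_t:=cN\sigma_t^2\,\frac{\Psi_t}{\Psi_0},
\]
where $c$ is small and then $C$ is large. By the case already proved, $|f_T|\le\lambda$ w.h.p. From now on we fix $t$ and omit it from the notation.

\emph{Step 2: the moves.} Mark the supports of $u$ and $v$. The moves are the doubly generic switchings and their reverses, each with weight $1/(Nd)$. They preserve $\Omega_{uv}$ and $\cP_{uv}$.

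For a bounded function of the half-edges $1$ and $3$, the sum $\av\cdot$ equals $Nd$ times the average over independent uniform half-edges, up to $O(dN^{2/3})$. Such errors are negligible below, because $\sigma\gtrsim N^{-\eps}$.

The identity $\partial_\omega\cS^\circ=\cS^\circ J\cS^\circ$, evaluated on $\Pi u$ and $\Pi v$, gives
\begin{equation}\label{der}
-\partial_tf=\omega\sum_\alpha\cS_{u\alpha}\cS_{\bar\alpha v}+O(1)=\av\phi+O(dN^{2/3}),\qquad\phi:=\omega\cS_{u1}\cS_{2v}.
\end{equation}

For a doubly generic move, $\cP$ and $\tilde\cP$ vanish on $\{1,2,3,4\}^2$, so $\cS$ and $\tS$ are $O(\Lambda)$ there. Put $W:=\max_{1\le\alpha\le4}(|\cS_{u\alpha}|+|\cS_{v\alpha}|)$. By \eqref{Sres}, for $\alpha,\beta\in\{1,2,3,4\}$,
\begin{equation}\label{pert}
\tS_{\alpha\beta}=\cS_{\alpha\beta}+O(|\omega|\Lambda^2),\qquad\tS_{u\alpha}=\cS_{u\alpha}+O(|\omega|\Lambda W),\qquad|\phi|+|\tilde\phi|+|\tilde f-f|\lesssim|\omega|W^2.
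\end{equation}
The middle estimate also holds for $v$.

By \eqref{ward}, $\E^\alpha|\cS_{\alpha\beta}|^2\lesssim\sigma^2$ if $\beta$ is $u$, $v$ or a half-edge. The entry $P_{ux}$ vanishes for all but $N^{1/2}$ vertices $x$. Hence Lemma \ref{six} and \eqref{micro} show that, w.h.p.,
\begin{equation}\label{W}
\av{W^6}\lesssim Nd\,(M\sigma)^6,\qquad M:=\Psi^{-1/12}.
\end{equation}

\emph{Step 3: the drift.} Expand $\tilde\phi=\omega\tS_{u1}\tS_{3v}$ using \eqref{Sres}. The leading term $\omega\cS_{u1}\cS_{3v}$ has average zero by \eqref{means}. The remainder after first order is $O(|\omega|^3\Lambda^2W^2)$. The first order terms have the form $\pm\omega^2\cS_{u\alpha}\cS_{\beta1}\cS_{3v}$ with $\alpha,\beta\in\{1,2,3,4\}$, up to exchanging the two edges and $u$ with $v$. We bound the average of the triple product in three cases.
\begin{itemize}
\item If $\beta\in\{3,4\}$, one of the two edges enters exactly two factors. Averaging over that edge first and using the Cauchy--Schwarz inequality gives $O(\sigma^3)$.
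\item If $\alpha,\beta\in\{1,2\}$, the average of the factor $\cS_{3v}$ is zero.
\item If $\beta\in\{1,2\}$ and $\alpha\in\{3,4\}$, the average factorizes. By \eqref{means} it is $O(\sigma^2(|g-m_d|+1/N))$.
\end{itemize}
Since $d|\omega|^2\lesssim1$, Proposition \ref{trace} now gives
\begin{equation}\label{drift}
|\av{\tilde\phi}|\lesssim N\sigma^2\big(\sigma+|g-m_d|+\Lambda^2\big)\lesssim N\sigma^2K^{3/4}\Psi.
\end{equation}

Let $\theta:=(\phi-\tilde\phi)\,\mathbf 1(|\tilde f-f|\le\lambda/p)$, so that $\tilde\theta=-\theta$. By \eqref{pert} and \eqref{W}, the truncation changes $\av{\phi-\tilde\phi}$ by at most a constant times
\[
(p/\lambda)^2|\omega|^3Nd\,(M\sigma)^6\lesssim N\sigma^2M^6\Psi^2\le N\sigma^2\Psi.
\]
Together with \eqref{der} and \eqref{drift}, this shows that $|\partial_tf+\av\theta|\le\lambda\tau$ w.h.p.

\emph{Step 4: the variance.} By \eqref{Sres} and \eqref{pert}, both $\phi-\tilde\phi$ and $\tilde f-f$ are sums of boundedly many terms of three kinds:
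\[
\pm\omega\cS_{u\alpha}\cS_{\beta v}\ \ (\alpha\beta\text{ a new edge}),\qquad\pm\omega\tS_{u\alpha}\tS_{\beta v}\ \ (\alpha\beta\text{ an old edge}),\qquad O(|\omega|\Lambda W^2).
\]
So \eqref{ctrl} holds with
\[
V:=C|\omega|^2\Big(\sum_{\alpha\beta\text{ new}}|\cS_{u\alpha}\cS_{\beta v}|^2+\Lambda^2W^4\Big),
\]
where the sum runs over both orientations of each new edge. The two ends of a new edge are averaged independently. Hence
\[
\av V\lesssim N\sigma^4(1+\Lambda^2M^4)\lesssim N\sigma^2\Psi^2/p,
\]
and so $\av V\le\tau\lambda^2/p$. By \eqref{int}, Lemma \ref{stein}(ii) applies. It gives $|X_{uv}(z)|\lesssim K^{3/4}\Psi(z)$ w.h.p.
\end{proof}

\section{Isotropic local law}\label{s:iso}

A random matrix is \emph{exchangeable} if its law is invariant under simultaneous permutations of rows and columns. In \cite[Section 8]{BKY}, moments of its quadratic forms are compared with moments of single entries, at the cost of a power of the order of the moment. Comparing with sparse vectors instead costs only a constant.

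\begin{lemma}\label{exch}
Let $Y$ be a real exchangeable $N\times N$ matrix, and let $p\le N/4$ be a positive even integer. Suppose that $\|Y_{uv}\|_{L^p}\le1$ for all real unit vectors $u,v$ with at most $2p$ nonzero entries. Then $\|Y_{uv}\|_{L^p}\lesssim1$ for all real unit vectors $u,v\perp\be$.
\end{lemma}

\begin{proof}
Let $l:=\lfloor N/4\rfloor$, and let $w_1,\dots,w_{2l}$ be disjointly supported vectors of the form $(e_i-e_j)/\sqrt2$. Suppose first that $u=\sum_{a\le l}c_aw_a$ and that $v$ lies in the span of $w_{l+1},\dots,w_{2l}$, both with norm at most one.

The joint law of the variables $\zeta_a:=Y_{w_av}$, $a\le l$, is invariant under permutations and sign changes. Hence
\[
\E\Big(\sum_ac_a\zeta_a\Big)^p=\sum_{\{B_1,\dots,B_t\}}\E\Big[\prod_{b=1}^t\zeta_b^{|B_b|}\Big]\sum_{a_1,\dots,a_t\text{ distinct}}\ \prod_{b=1}^tc_{a_b}^{|B_b|}.
\]
The outer sum runs over the partitions of $\{1,\dots,p\}$ into blocks of even size, so all terms are nonnegative. If $\max_ac_a^2\le1/p$, the inner sum is at most $p^{t-p/2}$. If $c_a=p^{-1/2}\mathbf 1(a\le p)$, it is at least $2^{-t}p^{t-p/2}$.

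After removing the $p$ largest coefficients of $u$, we may therefore replace the rest by $p^{-1/2}\sum_{a\le p}w_a$ at the cost of a factor $2$ in the $L^p$ norm. Doing the same for $v$ gives $\|Y_{uv}\|_{L^p}\le9$.

For general $u,v\perp\be$, choose the $w_a$ uniformly at random. Let $u'$ be the projection of $u$ onto the span of the first $l$ vectors, and let $v'$ be the projection of $v$ onto the span of the last $l$. For $i\ne j$,
\[
\frac{N(N-1)}{l^2}\,\E\,u'_iv'_j=\E\,(u_i-u_x)(v_j-v_y)=u_iv_j+O\Big(\frac{(|u_i|+|u_j|)(|v_i|+|v_j|)}N+\frac1{N^2}\Big),
\]
where $x\ne y$ are uniform outside $\{i,j\}$. Also $u'_iv'_i=0$ and $\sum_i|u_iv_i|\le1$. Thus $uv^T$ is a bounded multiple of $\E\,u'v'^T$ plus a matrix whose entries have bounded absolute sum. Minkowski's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
Constants may now depend on $D$. Let $p$ be an even integer with $D'\log N\le p\le2D'\log N$, where $D'$ is large in terms of $D$. Use the sparse regime if $d\le N^\delta$, and otherwise the dense regime with $k=\lfloor\log N\rfloor$. Set
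\[
Y:=\mathbf 1_\Omega\,\frac{G-mI}{\Phi+d^{-1/2}+N^{-\delta/3}}.
\]
This matrix is exchangeable. For test vectors, integrating Corollary \ref{tail} and using \eqref{Pbd} gives $\|\mathbf 1_{\Omega_{uv}}Y_{uv}\|_{L^{3p}}\le C$.

In the sparse regime we must remove the indicator. Let $\nu_u$ be the number of points in the support of $u$ that lie within distance $R$ of an earlier point of the support. By exchangeability, $\P(\nu_u\ge t)\le N^{-t/2}$ for integers $t\ge0$, so $\|1+\nu_u\|_{L^{3p}}\le C$. The support splits into $1+\nu_u$ separated sets. Hence
\[
|Y_{uv}|\le(1+\nu_u)(1+\nu_v)\max_{u',v'}\mathbf 1_{\Omega_{u'v'}}|Y_{u'v'}|,
\]
where $u'$ and $v'$ run over the normalized restrictions of $u$ and $v$ to subsets of their supports. There are at most $4^k\le4^p$ such pairs, so H\"older's inequality gives $\|Y_{uv}\|_{L^p}\le C$.

A unit vector with at most $2p$ nonzero entries splits into a bounded number of vectors with at most $k$ nonzero entries. Lemma \ref{exch}, applied to the real and imaginary parts of $Y$, therefore gives $\|Y_{uv}\|_{L^p}\le C$ for all real unit vectors $u,v\perp\be$. By Markov's inequality, $|Y_{uv}|\le\ee C$ outside an event of probability $N^{-D'}$.

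Uniformity in $z$ and the change of normalization follow as in the proof of Theorem \ref{main}. Here we use that Lemma \ref{extend}, with $P$ replaced by $mI$, holds for arbitrary real unit vectors.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ba} H. Bass, The Ihara--Selberg zeta function of a tree lattice, \emph{Internat. J. Math.} 3 (1992).
\bibitem{BHKY} R. Bauerschmidt, J. Huang, A. Knowles and H.-T. Yau, Edge rigidity and universality of random regular graphs of intermediate degree, arXiv:1910.10121.
\bibitem{BHY} R. Bauerschmidt, J. Huang and H.-T. Yau, Local Kesten--McKay law for random regular graphs, arXiv:1609.09052.
\bibitem{BKY} R. Bauerschmidt, A. Knowles and H.-T. Yau, Local semicircle law for random regular graphs, arXiv:1503.08702.
\bibitem{BL} L. Benigni and P. Lopatto, Optimal delocalization for generalized Wigner matrices, \emph{Adv. Math.} 396 (2022).
\bibitem{Bo} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).
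\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{Ch} S. Chatterjee, Stein's method for concentration inequalities, \emph{Probab. Theory Related Fields} 138 (2007).
\bibitem{Fr} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \emph{Mem. Amer. Math. Soc.} 195 (2008).
\bibitem{He} Y. He, Spectral gap and edge universality of dense random regular graphs, arXiv:2203.07317.
\bibitem{HHW} Y. He, J. Huang and X. Wang, Bulk universality of random regular graphs, arXiv:2610.08127.
\bibitem{HK} J. Henheik and A. Knowles, Bernoulli flow for Erd\H os--R\'enyi graphs, arXiv:2609.15566.
\bibitem{HMY1} J. Huang, T. McKenzie and H.-T. Yau, Optimal eigenvalue rigidity of random regular graphs, arXiv:2405.12161.
\bibitem{HMY2} J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.
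\bibitem{HY} J. Huang and H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, arXiv:2102.00963.
\bibitem{McK} B. D. McKay, Asymptotics for symmetric $0$-$1$ matrices with prescribed row sums, \emph{Ars Combin.} 19A (1985).
\bibitem{MS} S. J. Montgomery-Smith, The distribution of Rademacher sums, \emph{Proc. Amer. Math. Soc.} 109 (1990).
\bibitem{OAI} OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{Pa} L. A. Pastur, On the spectrum of random matrices, \emph{Theoret. Math. Phys.} 10 (1972).
\bibitem{SW} P. von Soosten and S. Warzel, Random characteristics for Wigner matrices, \emph{Electron. Commun. Probab.} 24 (2019).
\bibitem{VW} V. Vu and K. Wang, Random weighted projections, random quadratic forms and random eigenvectors, \emph{Random Structures Algorithms} 47 (2015).
\end{thebibliography}

\end{document}
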